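\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\newtheorem{thm}{Theorem}
\newtheorem{cor}{Corollary}
\newtheorem{lem}{Lemma}
\newcommand{\K}{\mathbb K}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathsf E}
\newcommand{\T}{\mathsf T}
\newcommand{\Trim}{\mathsf{Trim}}
\newcommand{\Keep}{\mathsf{Keep}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\title{Compressive Phase Retrieval in Nearly Linear Time\\
with an Optimal Number of Measurements}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give a compressive phase retrieval scheme that recovers every $k$-sparse vector in dimension $d$ from $O(k\log\frac{ed}{k})$ intensities in time nearly linear in $d$, for every $k\le d$. The guarantee covers real and complex signals, approximate sparsity, adversarial noise of unknown size, and a constant fraction of arbitrary outliers.

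Bahmani and Romberg, and Iwen, Viswanathan and Wang, reached this number of measurements in polynomial time by nesting two dense random matrices. Known fast substitutes for these matrices require additional logarithmic factors in the number of rows or cease to be fast when $k$ exceeds $\sqrt d$. This obstacle is present even for linear measurements.

We remove it with a recursive product of Hadamard and random sign matrices whose submatrices have small norm up to linear size. The construction also yields restricted isometries and Johnson--Lindenstrauss maps with the optimal number of rows and multiplication time $O(d\log d\,(\log\log d)^2)$, with no restriction on the sparsity or on the number of points.
\end{abstract}

\section{Introduction}

\subsection{Problem setting}

Let $\K$ be $\R$ or $\mathbb C$. In \emph{compressive phase retrieval} (CPR), a vector $x^\star\in\K^d$ that is $k$-sparse, or nearly so, must be estimated up to a global phase from
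\[
y_i=|a_i^*x^\star|^2+z_i,\qquad i=1,\dots,n,
\]
where $z\in\R^n$ is noise. Following \cite{BR,IVW1}, we use nested sensing vectors $a_i=\Psi^\T w_i$, with $\Psi\in\R^{m\times d}$ and $w_i\in\K^m$, $m\ge2$. If $W$ is the $n\times m$ matrix with rows $w_i^*$, then $y=|W\Psi x^\star|^2+z$ entrywise.

The main theorem of Bahmani and Romberg \cite{BR} concerns a real Gaussian $W$ and a restricted isometry $\Psi$. It states that two convex programs estimate $x^\star x^{\star\T}$ to Frobenius error $O(\varepsilon/\sqrt n)$ for all $k$-sparse $x^\star$, given a bound $\|z\|_2\le\varepsilon$, and it allows $n=O(k\log\frac{ed}k)$. The programs have $m^2$ and $d^2$ variables. We aim to keep this sample complexity, uniformity and accuracy while spending nearly linear time.

\paragraph{Assumptions}
For $f,f'\in\K^n$, let $\Delta(f,f')$ be the quadratic Wasserstein distance between the empirical distribution of the points $(f_i,f'_i)$ and the standard Gaussian distribution on $\K^2$. Matching points by index shows that $\Delta$ is $n^{-1/2}$-Lipschitz on $\K^{2n}$. The decoder is analyzed under three deterministic conditions, in which $\eta$ and $\beta$ are small absolute constants.
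\begin{enumerate}[label=\textbf{A\arabic*.},ref=A\arabic*]
\item\label{A1} $\Delta(Wu,Wv)\le\eta$ for all orthonormal $u,v\in\K^m$.
\item\label{A2} $\frac34\|x\|^2\le\|\Psi x\|^2\le\frac54\|x\|^2$ for all $6k$-sparse $x$.
\item\label{A3} $|z_i|\le\zeta$ for all but at most $\beta n$ indices $i$.
\end{enumerate}
Since $\Psi$ is real, \ref{A2} for real vectors implies \ref{A2} for complex vectors. By Markov's inequality, \ref{A3} always holds with
\begin{equation}\label{eq:markov}
\zeta=\frac{\|z\|_1}{\beta n}\le\frac{\|z\|_2}{\beta\sqrt n}.
\end{equation}
Gaussian matrices satisfy \ref{A1} and \ref{A2}. The main task is to satisfy them with fast matrices of the same size.

\paragraph{Notation}
We write $\|\cdot\|$ for the Euclidean and operator norms, and $\circ$ for the entrywise product. We put $\dist(u,v)=\min_{\omega\in\K,|\omega|=1}\|u-\omega v\|$ and $\sgn s=s/|s|$, with $\sgn0=1$. The $\ell_1$-distance from $x$ to the $k$-sparse vectors is $\sigma_k(x)$. The map $\Keep_s$ retains the $s$ entries of largest modulus and zeroes the others, and $\Trim_s(x)=x-\Keep_s(x)$. The variable $g$ is standard Gaussian in $\K$, so $\E|g|^2=1$, and $\mu$ is the median of $|g|$. The density of $|g|$ is at most $1$. The symbols $C$, $c$ and $\lesssim$ involve absolute constants, and $\zeta/0$ is read as $\infty$. Time means the number of arithmetic operations and comparisons. We assume $d\ge16$.

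\subsection{Contributions}

For every $1\le k\le d$ we construct a design and a decoder that
\begin{itemize}
\item use $O(k\log\frac{ed}k)$ measurements and $O(d\log d\,(\log\log d)^2)$ operations per iteration, and converge geometrically;
\item achieve the $\ell_2/\ell_1$ error bound for all signals with one design, and depend on the noise only through the quantile $\zeta$, which need not be known.
\end{itemize}
To our knowledge, no earlier scheme has this sample complexity and uniform error bound in nearly linear time when $k\ge d^{1/2+c}$, even if the phases are observed. For $k=d$ we obtain uniform, outlier-robust phase retrieval from $O(d)$ intensities in nearly linear time. The main new idea is Lemma~\ref{lem:amplify}, which enlarges the scale at which an orthogonal matrix obeys an uncertainty principle without adding any rows.

\subsection{Related work}

The closest results are \cite{BR} and the independent work of Iwen, Viswanathan and Wang \cite{IVW1}. The latter already treats complex, approximately sparse signals, with noise measured by $\|z\|_1/n$. Tolerance of outliers is known for Gaussian phase retrieval \cite{ZCL,DR}. These results use dense matrices. Even with gradient methods in place of convex programs, one multiplication by a Gaussian $W$ takes time of order $k^2\log^2\frac{ed}{k}$. Combining known tools therefore gives time $d+k^2$ up to logarithmic factors. We remove the quadratic term.

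Some CPR methods run in sublinear time, under weaker guarantees. The scheme of \cite{IVW2} uses $O(k\log^4k\log d)$ measurements. It is nonuniform, and its noise bound loses polynomial factors. The results of Li and Nakos \cite{LN} are also nonuniform, and they restrict the phases of approximately sparse signals. For unconstrained Gaussian sensing vectors, the $\ell_2/\ell_1$ bound is attained at the optimal sample size by a nonconvex program \cite{GWX,XX}, and efficiently from about $k^3$ measurements \cite{CM}. For coded diffraction patterns, PhaseLift succeeds with $O(d\log d)$ measurements \cite{HL}. Cascades of fast transforms and random masks were proposed as practical substitutes for Gaussian matrices in \cite{Hu}.

Fast dimension reduction goes back to Ailon and Chazelle \cite{AC}. Restricted isometries and Johnson--Lindenstrauss maps with the optimal number of rows and $O(d\log d)$ multiplication time are known when the sparsity, or the logarithm of the number of points, is at most about $\sqrt d$ \cite{AL1,AR,Jain,Chi}. The nearly linear time constructions that go beyond this range have additional logarithmic factors in the number of rows \cite{RV,AL2,KW,NPW}. Theorem~\ref{thm:fast} has neither limitation.

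Several ingredients are borrowed. Iterated Hadamard and sign matrices appear in \cite{AL1,AR}. Separating the large entries before using the random signs is the method of \cite{AL2,KW}. Spreading vectors one scale at a time, at the price of increasing the dimension, is the approach of \cite{Ind}. The decoder combines initialization by ranked magnitudes \cite{CFL,WGE,DR}, amplitude iterations \cite{WGE,Wal}, truncation by order statistics \cite{ZCL}, and iterative hard thresholding \cite{BD}. We analyze it in full because the rows of our $W$ are dependent.

\section{Main Results}

\subsection{Algorithm}

The first stage of Algorithm~1 estimates $u^\star=\Psi x^\star$, and the second recovers $x^\star$ from that estimate. Neither stage lifts the problem to matrices. Put $\lambda=10^{-12}$ and $q=\lfloor\lambda n\rfloor$.

\medskip
\noindent\fbox{\parbox{0.97\textwidth}{
\textbf{Algorithm 1.} \emph{Input:} $y$, $W$, $\Psi$, $k$, and an integer $L\ge\log_2m$. \emph{Output:} $\widehat x=x_L$.
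\begin{enumerate}
\item \emph{Phase retrieval stage.} Let $b_i=\sqrt{\max(y_i,0)}$, and let $\bar b$ be the $\lceil n/2\rceil$-th smallest $b_i$. Draw a standard Gaussian $\xi\in\K^m$ and set
\[
M=\frac1n\sum_{i:\,b_i>\bar b}w_iw_i^*-\frac12I,\qquad
u_0=\frac{\bar b}{\mu}\,\frac{M^L\xi}{\|M^L\xi\|}
\]
($u_0=0$ if $M^L\xi=0$). For $0\le t<4L$, set
\[
u_{t+1}=u_t-\tfrac1nW^*\,\Trim_q\big(Wu_t-b\circ\sgn(Wu_t)\big).
\]
\item \emph{Sparse estimation stage.} Let $x_0=0$. For $0\le t<L$, set
\[
x_{t+1}=\Keep_{2k}\big(x_t+\Psi^\T(u_{4L}-\Psi x_t)\big).
\]
\end{enumerate}}}
\medskip

The matrix $M$ is never formed. With linear-time selection, the algorithm needs $O(L)$ multiplications by $W$, $\Psi$ and their adjoints, and $O(L(n+d))$ other operations.

\paragraph{Post-processing.}
The output is $2k$-sparse. The lifted estimate $\widehat X=\widehat x\widehat x^*$ is therefore already sparse, positive semidefinite and of rank at most one. It can be kept in factored form.

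\paragraph{Alternatives.}
The vector $\xi$ only starts the power method. Using a leading eigenvector of $M$ instead gives a slower, deterministic decoder with the same error bound. The first stage uses no property of $\Psi$, so it can also precede other linear decoders.

\subsection{Accuracy guarantees}

Our main result is the following.

\begin{thm}\label{thm:main}
There are absolute constants $\beta,C>0$ such that, for all $1\le k\le d$, one can draw $\Psi$ and $W$ with $m\le n\le Ck\log\frac{ed}k$ for which Algorithm~1 runs in time
\[
O\big(L\,d\log d\,(\log\log d)^2\big).
\]
With probability at least $1-1/n$, the design has the following property. For every $x^\star\in\K^d$, every $z$ and $\zeta$ obeying \ref{A3}, and every $L\ge\log_2m$, the output satisfies
\begin{equation}\label{eq:main}
\dist(\widehat x,x^\star)\le C\left(\frac{\sigma_k(x^\star)}{\sqrt k}
+\min\Big\{\sqrt\zeta,\frac{\zeta}{\|x^\star\|}\Big\}+2^{-L}\|x^\star\|\right)
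\end{equation}
with probability at least $1-2^{-L}$ over $\xi$.
\end{thm}

The signal and the noise may depend on the design. The number of measurements has optimal order once $k$ exceeds a constant. Indeed, for any scheme obeying \eqref{eq:main}, vectors in the kernel of the sensing matrix cannot be distinguished from zero, so they satisfy $\|x\|\lesssim\|x\|_1/\sqrt k$. The Garnaev--Gluskin bound on Gelfand widths \cite[Chapter 10]{FR} then gives $n\gtrsim k\log\frac{ed}k$.

Theorem~\ref{thm:main} follows from one statement about the decoder and one about fast matrices. All three theorems are proved in Section~\ref{sec:proofs}.

\begin{thm}\label{thm:decoder}
There are absolute constants $\eta,\beta,C>0$ such that, under \ref{A1}--\ref{A3}, Algorithm~1 satisfies \eqref{eq:main} with probability at least $1-2^{-L}$ over $\xi$.
\end{thm}

\begin{thm}\label{thm:fast}
\begin{enumerate}[label=\textup{(\alph*)}]
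\item Let $0<\epsilon<1$, and let $m\ge C\epsilon^{-2}$ be a power of two. There are a random matrix $\Psi\in\R^{m\times d}$ and an event $\mathcal E$ of probability at least $1-m^{-3}$ such that, for every unit $x\in\R^d$,
\[
\mathsf P\big(\,|\|\Psi x\|^2-1|>\epsilon\ \big|\ \mathcal E\big)\le8e^{-c\epsilon^2m}.
\]
Multiplication by $\Psi$ or $\Psi^\T$ takes time $O(m+d\log d\,(\log\log d)^2)$. It takes time $O_\theta(d\log d)$ if $m\le d/(\log d)^\theta$ for a fixed $\theta>0$.
\item For every $\eta>0$ there is $C_\eta$ such that, if $n\ge C_\eta m$ is a power of two, there is a random $W\in\K^{n\times m}$ that obeys \ref{A1} with probability at least $1-2n^{-3}$. Multiplication by $W$ or $W^*$ takes time $O(n\log n\,(\log\log n)^2)$.
\end{enumerate}
\end{thm}

By a union bound, part (a) embeds any $P$ points in dimension $O(\epsilon^{-2}\log P)$ with distortion $1\pm\epsilon$. The next corollary puts Theorem~\ref{thm:main} in the form used in \cite{BR}.

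\begin{cor}
Suppose that \eqref{eq:main} holds with the least $\zeta$ allowed by \ref{A3}, and that $x^\star$ is $k$-sparse. Then $X^\star=x^\star(x^\star)^*$ satisfies
\[
\|\widehat X-X^\star\|_F\lesssim\zeta+2^{-L}\|X^\star\|_F
\lesssim\frac{\|z\|_2}{\sqrt n}+2^{-L}\|X^\star\|_F .
\]
\end{cor}
\begin{proof}
With $\delta=\dist(\widehat x,x^\star)$, the left side is at most $2\delta\|x^\star\|+\delta^2$. Insert \eqref{eq:main}, bounding the minimum by $\zeta/\|x^\star\|$ in the first term and by $\sqrt\zeta$ in the second. Then use \eqref{eq:markov}.
\end{proof}

The fast design has a polynomially small failure probability, whereas that of \cite{BR} is exponentially small. The loss comes only from the auxiliary matrices $V$ of Lemma~\ref{lem:flat}: once good ones are fixed, the failure probability is $e^{-cn}$. Theorem~\ref{thm:decoder} also applies to the Gaussian design of \cite{BR}, with probability $1-e^{-cn}$. Our constants are very large, and we make no claim about practical performance.

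\section{Proofs}\label{sec:proofs}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Take a $1/4$-net of the unit sphere in each coordinate subspace of $\R^d$ of dimension $\min(6k,d)$. Together these nets have $\exp(O(k\log\frac{ed}k))$ points. Let $m$ be the least power of two above a large multiple of $k\log\frac{ed}k$, and apply Theorem~\ref{thm:fast}(a) to these points with $\epsilon=1/8$. The norm of a symmetric matrix is at most twice the maximum modulus of its quadratic form on a $1/4$-net. Hence \ref{A2} fails with probability at most $m^{-3}+e^{-cm}$.

Take $\eta$ from Theorem~\ref{thm:decoder}, and take $W$ from Theorem~\ref{thm:fast}(b) with the least admissible $n$. Then $n=O(m)=O(d)$, and the total failure probability is below $1/n$ if the multiple defining $m$ is large enough. Theorem~\ref{thm:decoder} and the operation count after Algorithm~1 finish the proof.
\end{proof}

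\subsection{The decoder}

\begin{proof}[Proof of Theorem~\ref{thm:decoder}]
Choose $\beta$ from Lemma~\ref{lem:stage} below, and then $\eta$ from Lemma~\ref{lem:gauss}. Put
\[
\sigma=\sigma_k(x^\star)/\sqrt k,\qquad
\tau=\min\{\sqrt\zeta,\zeta/\|x^\star\|\},\qquad
\bar x=\Keep_{2k}(x^\star).
\]
Sort the entries of $x^\star$ by decreasing modulus and split them into blocks of size $k$. The Euclidean norm of a block is at most $k^{-1/2}$ times the $\ell_1$-norm of the preceding block. Summing from the third block on, and using \ref{A2}, gives $\|x^\star-\bar x\|\le\sigma$ and $\|\Psi(x^\star-\bar x)\|\le2\sigma$. Consequently
\begin{equation}\label{eq:unorm}
\tfrac12\|x^\star\|-3\sigma\le\|u^\star\|\le2\|x^\star\|+2\sigma .
\end{equation}

Let $f=Wu^\star$. Since $|b_i^2-|f_i|^2|\le|z_i|$, we have $|b_i-|f_i||\le\min\{\sqrt{|z_i|},|z_i|/|f_i|\}$. By Lemma~\ref{lem:gauss}(iii), at most $2\beta n$ indices have $|f_i|<\beta\|u^\star\|$. Thus the hypothesis of Lemma~\ref{lem:stage} holds with
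\[
\nu=\min\{\sqrt\zeta,\ \zeta/(\beta\|u^\star\|)\}.
\]
If $\sigma\le\|x^\star\|/12$, then \eqref{eq:unorm} gives $\nu\lesssim\tau$. Otherwise $\nu\le\sqrt\zeta\le\|x^\star\|+\tau\le12\sigma+\tau$. Multiply $x^\star$ by the unimodular scalar that best aligns $u^\star$ with $u_{4L}$. Lemma~\ref{lem:stage} then shows that, with probability at least $1-2^{-L}$, the vector $e=u_{4L}-\Psi\bar x$ obeys
\[
\|e\|\lesssim\sigma+\tau+2^{-L}\|x^\star\|.
\]

The second stage is handled by the standard argument \cite{BD,FR}. The iterate $x_{t+1}$ is a best $2k$-sparse approximation of
\[
v_t=\bar x+(I-\Psi^\T\Psi)(x_t-\bar x)+\Psi^\T e.
\]
Let $S$ be the union of the supports of $x_{t+1}$ and $\bar x$. Then $\|x_{t+1}-(v_t)_S\|\le\|\bar x-(v_t)_S\|$. The union of $S$ and the support of $x_t$ has at most $6k$ elements, so \ref{A2} gives
\[
\|x_{t+1}-\bar x\|\le2\|(v_t-\bar x)_S\|\le\tfrac12\|x_t-\bar x\|+3\|e\|.
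\]
Hence $\|x_L-x^\star\|\le2^{-L}\|x^\star\|+6\|e\|+\sigma$, which proves \eqref{eq:main}.
\end{proof}

\begin{lem}\label{lem:gauss}
Let $\kappa=\E[|g|^2\mathbf 1_{|g|>\mu}]-\frac12>0$. For every $\beta\in(0,1)$ there is $\eta>0$ such that \ref{A1} implies the following, for all unit vectors $u$ and all vectors $h$.
\begin{enumerate}[label=\textup{(\roman*)}]
\item $\|\frac1nW^*W-I\|\le\beta$.
\item $\|(Wh)_S\|\le2t^{1/4}\sqrt n\,\|h\|$ whenever $t\ge\beta$ and $|S|\le tn$.
\item The empirical distribution function of the $|w_i^*u|$ is uniformly within $\beta$ of the distribution function of $|g|$.
\item $\big\|\frac1n\sum_{i:|w_i^*u|>\mu}w_iw_i^*-\frac12I-\kappa uu^*\big\|\le\beta$.
\item If $u^*h$ is real, then $\sum_i\big[\im\big(\overline{\sgn(w_i^*u)}\,w_i^*h\big)\big]^2\le\frac9{16}n\|h\|^2$.
\end{enumerate}
\end{lem}
\begin{proof}
Convergence in the quadratic Wasserstein distance is equivalent to weak convergence together with convergence of the second moment \cite[Theorem 6.9]{Vil}. It therefore implies convergence of the integral of any function that has at most quadratic growth and is continuous almost everywhere for the limit. Given finitely many such functions $\varphi$ on $\K^2$, we can thus choose $\eta$ so that each average $\frac1n\sum_i\varphi(w_i^*u,w_i^*v)$ is as close as we wish to its Gaussian value, for all orthonormal $u,v$.

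For (i), use $\varphi(s,s')=|s|^2$. For (iii), use $\mathbf 1_{|s|\le t}$ for a fine finite grid of quantiles $t$, and monotonicity. Next write $h=c_1u+c_2v$, with $u,v$ orthonormal and $c_2\ge0$. For (iv), expand the quadratic form at $h$ and use the products of $\mathbf 1_{|s|>\mu}$ with $|s|^2$, $|s'|^2$ and $\bar ss'$. Their Gaussian means are $\frac12+\kappa$, $\frac12$ and $0$. In (v), $c_1$ is real, so the sum is $nc_2^2$ times the average of $[\im(\overline{\sgn s}\,s')]^2$. The Gaussian mean of this function is at most $\frac12$.

For (ii), let $\|h\|=1$. By \ref{A1}, a uniform index $i$ can be coupled with $g$ so that $\E|w_i^*h-g|^2\le\eta^2$. If $\eta\le\beta/2$, then Cauchy--Schwarz and $\E|g|^4\le3$ give
\[
n^{-1/2}\|(Wh)_S\|\le\eta+(\E|g|^2\mathbf 1_{i\in S})^{1/2}\le\eta+(3t)^{1/4}\le2t^{1/4}.\qedhere
\]
\end{proof}

\begin{lem}[Phase retrieval stage]\label{lem:stage}
Let $\beta$ be a sufficiently small absolute constant, and assume \textup{(i)--(v)}. Suppose that $|b_i-|w_i^*u^\star||\le\nu$ outside a set $B_0$ of at most $3\beta n$ indices. Then, with probability at least $1-2^{-L}$,
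\[
\dist(u_{4L},u^\star)\le C\nu+2^{-L}\|u^\star\|.
\]
\end{lem}
\begin{proof}
Put $\rho=\lambda^2$ and assume $\beta\le\rho/18$. By (i), $\|W\|\le1.01\sqrt n$.

\emph{Trimming.} For any $r,\tilde r\in\K^n$ and any set $B$ with $|B|\le q$, we claim that
\begin{equation}\label{eq:trim}
\|\Trim_q(r)-\tilde r\|\le3\max_{|S|\le q}\|\tilde r_S\|+2\|(r-\tilde r)_{B^c}\|.
\end{equation}
Let $S$ be the set that is trimmed. The left side is at most
\[
\|\tilde r_S\|+\|(r-\tilde r)_{B^c}\|+\|\tilde r_{B\setminus S}\|+\|r_{B\setminus S}\|.
\]
Since $|B\setminus S|\le|S\setminus B|$ and $S$ holds the largest entries of $r$, we have $\|r_{B\setminus S}\|\le\|r_{S\setminus B}\|\le\|\tilde r_S\|+\|(r-\tilde r)_{B^c}\|$. This proves \eqref{eq:trim}.

Now let $r=Wu_t-b\circ\sgn(Wu_t)$. Take any $v\in\K^m$, put $h=u_t-v$, and let $\tilde r$ satisfy $|\tilde r_i|\le|w_i^*h|$ for all $i$. We have
\[
u_{t+1}-v=(I-\tfrac1nW^*W)h+\tfrac1nW^*(Wh-\tilde r)-\tfrac1nW^*(\Trim_q(r)-\tilde r).
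\]
By (ii), the maximum in \eqref{eq:trim} is at most $0.002\sqrt n\|h\|$. Therefore, whenever $|B|\le\lambda n$,
\begin{equation}\label{eq:step}
\|u_{t+1}-v\|\le0.007\|h\|+\frac{1.01}{\sqrt n}\Big(\|Wh-\tilde r\|+2\|(r-\tilde r)_{B^c}\|\Big).
\end{equation}

\emph{Large noise.} By (i) and Markov's inequality, more than half of the $b_i$ are at most $2\|u^\star\|+\nu$. Thus $\|u_0\|\lesssim\|u^\star\|+\nu$. Taking $v=0$, $\tilde r=Wu_t$ and $B=B_0$ in \eqref{eq:step} gives
\[
\|u_{t+1}\|\le0.007\|u_t\|+3(\|u^\star\|+\nu).
\]
All iterates therefore have norm $O(\|u^\star\|+\nu)$. This proves the lemma if $u^\star=0$ or $\nu>\beta\|u^\star\|$. By homogeneity, we may now assume $\|u^\star\|=1$ and $\nu\le\beta$.

\emph{Initialization.} By (iii), the empirical distribution function of the $b_i$ is within $5\beta$ of that of $|g|$. The density of $|g|$ is bounded below near $\mu$, so $|\bar b-\mu|\lesssim\beta$. Outside $B_0$, the conditions $b_i>\bar b$ and $|w_i^*u^\star|>\mu$ can thus disagree only if $||w_i^*u^\star|-\mu|\lesssim\beta$. By (iii), they disagree at $O(\beta n)$ indices in all. Then (ii) and (iv) give
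\[
\|M-\kappa u^\star(u^\star)^*\|\lesssim\sqrt\beta.
\]
For small $\beta$, the matrix $M$ therefore has one eigenvalue above $\kappa/2$, with a unit eigenvector $v_1$ satisfying $\dist(v_1,u^\star)\lesssim\sqrt\beta$. All other eigenvalues have modulus $O(\sqrt\beta)$.

With probability at least $1-2^{-L}$, both $|v_1^*\xi|\ge2^{-L-1}$ and $\|\xi\|^2\le2^{L+1}m\le2^{2L+1}$ hold. The tangent of the angle between $M^L\xi$ and the span of $v_1$ is then at most $4^{L+1}(C\sqrt\beta)^L\lesssim\sqrt\beta$. It follows that $\dist(u_0,u^\star)\le\rho$ if $\beta$ is small enough.

\emph{Contraction.} Suppose that $\dist(u_t,u^\star)\le\rho$. Let $v$ be the unimodular multiple of $u^\star$ nearest to $u_t$, and let $h=u_t-v$, so that $v^*h$ is real. Put
\[
f=Wv,\qquad e=Wh,\qquad s_i=\sgn f_i,\qquad\tilde r_i=s_i\re(\bar s_ie_i).
\]
By (v), $\|Wh-\tilde r\|\le\frac34\sqrt n\|h\|$. Let
\[
B=B_0\cup\{i:|f_i|\le\lambda/4\}\cup\{i:|e_i|>\lambda/400\}.
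\]
By (iii) and Markov's inequality, $|B|/n\le3\beta+(\lambda/4+\beta)+(404\rho/\lambda)^2\le\lambda$. For $i\notin B$ we have $|e_i|\le|f_i|/100$, and
\begin{align*}
r_i-\tilde r_i={}&\sgn(f_i+e_i)\,(|f_i|-b_i)
+\big(\sgn(f_i+e_i)-s_i\big)\big(|f_i+e_i|-|f_i|\big)\\
&+s_i\big(|f_i+e_i|-|f_i|-\re(\bar s_ie_i)\big).
\end{align*}
The three terms have moduli at most $\nu$, $2|e_i|^2/|f_i|$ and $|e_i|^2/|f_i|$. Hence $|r_i-\tilde r_i|\le\nu+0.03|e_i|$, and \eqref{eq:step} yields
\[
\dist(u_{t+1},u^\star)\le\tfrac56\dist(u_t,u^\star)+3\nu\le\rho.
\]
Since $(5/6)^4<1/2$, induction gives $\dist(u_{4L},u^\star)\le2^{-L}\rho+18\nu$.
\end{proof}

\subsection{The fast matrices}

Let $N$ be a power of two, and let $H$ be the symmetric orthogonal Walsh--Hadamard matrix of order $N$. Its entries are $\pm N^{-1/2}$, and it can be applied in time $O(N\log N)$. The letter $D$, with any index, denotes a fresh diagonal matrix of independent uniform signs.

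For $1/N\le\alpha\le1$, split a vector as $x=x'+x''$ with $x'=\Keep_{\lceil\alpha N\rceil}(x)$, and define the norm $\|x\|_{(\alpha)}=\|x'\|$. Then
\begin{equation}\label{eq:split}
\|x''\|_\infty\le\|x\|_{(\alpha)}/\sqrt{\alpha N}.
\end{equation}
Let $\|V\|_{\alpha,\gamma}$ be the largest operator norm of a submatrix of $V$ with $\lceil\alpha N\rceil$ rows and $\lceil\gamma N\rceil$ columns.

We use the Gaussian and Talagrand concentration inequalities \cite{Led} in the following form. Let $F$ be a $K$-Lipschitz function of independent standard Gaussians, or a convex $K$-Lipschitz function of independent signs. For $p\ge1$, the probability that $F$ exceeds its mean by more than $CK\sqrt p$ is at most $2e^{-p}$. The same holds for the median.

\begin{proof}[Proof of Theorem~\ref{thm:fast}]
Call an orthogonal matrix $V$ \emph{$\alpha$-good} if $\|V\|_{\alpha,\alpha}\le\alpha^{1/3}$. For $1/N\le\alpha\le\alpha_*$, where $\alpha_*$ is an absolute constant, Lemma~\ref{lem:flat} below supplies fast $\alpha$-good matrices. It also shows that every such $V$ and every real unit $x$ satisfy
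\begin{equation}\label{eq:flat}
\mathsf P\big(\|VDx\|_{(\alpha)}>\alpha^{1/4}\big)\le e^{-\alpha N}.
\end{equation}

\emph{Part (a).} We first halve the dimension. Fix an $\alpha$-good $V$. Let $S$ select one coordinate from each pair $\{2i-1,2i\}$, independently and uniformly, and put $Q=\sqrt2\,SHD_1VD$. We claim that every unit $x$ satisfies
\begin{equation}\label{eq:half}
\mathsf P\big(|\|Qx\|^2-1|>C\sqrt\alpha\big)\le5e^{-\alpha N}.
\end{equation}

Let $v=VDx$, and fix $D$ with $\|v\|_{(\alpha)}\le\alpha^{1/4}$. Since $\E\|HD_1v''\|_4^4\le3/N$, the distance from $HD_1v''$ to the convex set $\{f:\|f\|_4^4\le6/N\}$ has median zero. It is a convex $\|v''\|_\infty$-Lipschitz function of the signs. By \eqref{eq:split} and concentration, it is $O(\alpha^{1/4})$ except with probability $2e^{-\alpha N}$. Adding $HD_1v'$, we obtain
\[
w:=HD_1v=f+e,\qquad\|f\|_4^4\le6/N,\qquad\|e\|\lesssim\alpha^{1/4}.
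\]
Given $w$, we have $\|Qx\|^2-1=\sum_i\varepsilon_i(w_{2i-1}^2-w_{2i}^2)$ with independent signs $\varepsilon_i$. The coordinates with $|e_j|>|f_j|$ contribute at most $4\|e\|^2\lesssim\sqrt\alpha$ in modulus. The others satisfy $\sum w_j^4\le96/N$. By Hoeffding's inequality, they contribute $O(\sqrt\alpha)$ except with probability $2e^{-\alpha N}$. This proves \eqref{eq:half}.

If $m\ge d$, let $\Psi$ pad with zeros. Otherwise pad to the dimension $2^Jm\in[d,2d)$. Put
\[
p=c\epsilon^2m\ge1,\qquad N_j=2^jm,\qquad\alpha_j=jp/N_j\qquad(1\le j\le J).
\]
For small $c$ we have $1/N_j\le\alpha_j\le\min(\alpha_*,2^{-j/2})$. Let $\Psi=Q_1\cdots Q_J$, where the $Q_j$ are independent halving maps with parameters $(N_j,\alpha_j)$. Let $\mathcal E$ be the event that all their matrices $V$ are good. It fails with probability at most $\sum_jN_j^{-3}\le m^{-3}$.

Condition on these matrices and apply \eqref{eq:half} successively. The total failure probability is at most $5\sum_je^{-jp}\le8e^{-p}$. The relative errors sum to at most
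\[
C\sum_j\sqrt{\alpha_j}\le C'\sqrt{p/m}\le\epsilon/2,
\]
so the overall relative error is at most $\epsilon$.

By Lemma~\ref{lem:flat}, the cost is
\[
O\Big(\sum_jN_j\log N_j\,\Big(1+\frac{\log\log N_j}{\log(1/\alpha_j)}\Big)^2\Big)=O\big(d\log d\,(\log\log d)^2\big).
\]
Suppose that $m\le d/(\log d)^\theta$. The levels with $N_j\le d/(\log d)^{\theta/2}$ cost $O_\theta(d\log d)$ in total. At the other levels, $\log(1/\alpha_j)\gtrsim j\gtrsim\theta\log\log d$, so they also cost $O_\theta(d\log d)$.

\emph{Part (b).} Let $N=n$, let $\alpha=\alpha(\eta)\le\alpha_*$ be small, and assume $n\ge1/\alpha$. Draw $V$ from Lemma~\ref{lem:flat} and condition on an $\alpha$-good outcome. Let $E:\K^m\to\K^n$ pad with zeros. Let $\Gamma$ be diagonal with independent entries $\gamma_j$, uniform on $[-\sqrt3,\sqrt3]$ if $\K=\R$ and uniform on the unit circle if $\K=\mathbb C$. In both cases $\gamma_j$ is a Lipschitz function of a real Gaussian variable. Define
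\[
W=\sqrt n\,H\Gamma VDE.
\]
This matrix has the stated multiplication time, and $\|W\|\le\sqrt{3n}$.

Fix orthonormal $u,v$, and put $f=VDEu$ and $h=VDEv$. These are again orthonormal. Applying \eqref{eq:flat} to real and imaginary parts gives $\|f\|_{(\alpha)},\|h\|_{(\alpha)}\le\alpha^{1/4}$, except with probability $4e^{-\alpha n}$. Fix such a $D$, and let
\[
Z=\Delta(\sqrt nH\Gamma f'',\sqrt nH\Gamma h'').
\]
Then $|\Delta(Wu,Wv)-Z|\lesssim\alpha^{1/4}$. By \eqref{eq:split}, $Z$ is an $O(\alpha^{1/4}/\sqrt{\alpha n})$-Lipschitz function of the Gaussians that generate $\Gamma$. It therefore exceeds its median by at most $C\alpha^{1/4}$, except with probability $2e^{-\alpha n}$.

We claim that this median tends to zero as $\alpha\to0$, uniformly in $n\ge1/\alpha$ and in $f,h$ as above. Consider any sequence of such data with $\alpha\to0$. The entries of $f''$ and $h''$ are at most $\alpha^{1/4}$ in modulus, and their Gram matrix tends to the identity. By the symmetry of the $\gamma_j$, each of the $n$ points defining $Z$ has the law of $\sum_j\gamma_j(f''_j,h''_j)$. By Lindeberg's theorem, this law tends to the standard Gaussian law on $\K^2$; in the complex case we use $\E\gamma_j^2=0$.

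The average of a fixed bounded $1$-Lipschitz function over the $n$ points obeys the same Lipschitz bound as $Z$. It therefore converges in probability to its Gaussian value. The empirical second moment is $\sum_j|\gamma_j|^2(|f''_j|^2+|h''_j|^2)$. Its mean tends to $2$ and its variance is $O(\sqrt\alpha)$. Using a countable family of test functions that determines weak convergence, and the characterization of Wasserstein convergence quoted in Lemma~\ref{lem:gauss}, we get $Z\to0$ in probability. This proves the claim.

We can thus fix $\alpha$, depending only on $\eta$, so that $\Delta(Wu,Wv)\le\eta/2$ except with probability $6e^{-\alpha n}$. The map $(u,v)\mapsto\Delta(Wu,Wv)$ is $\sqrt3$-Lipschitz, and the orthonormal pairs have an $\eta/4$-net of size at most $(1+C/\eta)^{4m}$. For $n\ge C_\eta m$, a union bound proves \ref{A1}, except with conditional probability $e^{-\alpha n/2}\le n^{-3}$.
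\end{proof}

The last step also applies to a Gaussian $W$. For a fixed pair, the median of $\Delta(Wu,Wv)$ tends to zero as $n\to\infty$ by the law of large numbers. Concentration, the bound $\|W\|\le3\sqrt n$ and a net then give \ref{A1} with probability $1-e^{-c_\eta n}$ for $n\ge C_\eta m$.

It remains to construct good matrices.

\begin{lem}\label{lem:signs}
Let $u,v\in\R^N$ be unit vectors, let $\alpha,\gamma\in[1/N,1]$, and let $p\ge1$. Each of the following holds with probability at least $1-2e^{-p}$:
\begin{align}
|u^\T Dv|&\le\|u\|_{(\alpha)}\Big(\|v\|_{(\alpha)}+\sqrt{2p/(\alpha N)}\Big),\label{eq:bil}\\
\|HDu\|_{(\gamma)}&\lesssim\sqrt{\gamma\log(e/\gamma)}+\|u\|_{(\alpha)}\Big(1+\sqrt{p/(\alpha N)}\Big).\label{eq:had}
\end{align}
\end{lem}
\begin{proof}
Split $u=u'+u''$ at scale $\alpha$. Cauchy--Schwarz gives $|u'^\T Dv|\le\|u\|_{(\alpha)}\|v\|_{(\alpha)}$. Hoeffding's inequality gives $|u''^\T Dv|\le\sqrt{2p}\,\|u''\|_\infty$ with the stated probability. With \eqref{eq:split}, this proves \eqref{eq:bil}.

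For \eqref{eq:had}, we have $\|HDu'\|_{(\gamma)}\le\|u\|_{(\alpha)}$. Each coordinate $Y_i$ of $\sqrt NHDu''$ is a Rademacher sum of variance at most one, so $\E e^{Y_i^2/4}\le\sqrt2$. With $s=\lceil\gamma N\rceil$, Jensen's inequality gives
\[
\exp\Big(\frac N{4s}\,\E\|HDu''\|_{(\gamma)}^2\Big)\le\frac1s\sum_{i=1}^N\E e^{Y_i^2/4}\le\frac{\sqrt2N}s.
\]
Thus $\E\|HDu''\|_{(\gamma)}\lesssim\sqrt{\gamma\log(e/\gamma)}$. This norm is a convex $\|u''\|_\infty$-Lipschitz function of the signs, so concentration and \eqref{eq:split} finish the proof.
\end{proof}

Let $\mathcal N_\alpha$ be a union of $1/4$-nets of the unit spheres of all coordinate subspaces of dimension $\lceil\alpha N\rceil$, chosen so that $\log|\mathcal N_\alpha|\lesssim\alpha N\log(e/\alpha)$. The usual net bounds give
\[
\|x\|_{(\alpha)}\le2\max_{u\in\mathcal N_\alpha}|u^\T x|,\quad
\|V\|_{\gamma,\alpha}\le2\max_{u\in\mathcal N_\alpha}\|Vu\|_{(\gamma)},\quad
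\|V\|_{\alpha,\alpha}\le2\max_{u,v\in\mathcal N_\alpha}|u^\T Vv|.
\]
Also, $\alpha N\log(e/\alpha)\ge\log N$ for $\alpha\ge1/N$. With $p=C\alpha N\log(e/\alpha)$, we can therefore apply Lemma~\ref{lem:signs} simultaneously to a family indexed by $\mathcal N_\alpha$ or $\mathcal N_\alpha^2$. The total failure probability is at most $\min(N^{-5},e^{-\alpha N})$.

\begin{lem}[Enlarging the scale]\label{lem:amplify}
Let $1/N\le\alpha\le\alpha_*$, with $\alpha_*$ a sufficiently small absolute constant, and let $V$ be $\alpha$-good. Put
\[
V_1=HD_1V,\qquad V_2=HD_2V_1^\T,\qquad V_3=V_2^\T D_3V_2 .
\]
Then $V_3$ is $\alpha^{2/3}$-good with probability at least $1-3N^{-5}$.
\end{lem}
\begin{proof}
Write $\alpha_1=\alpha^{2/3}$, $\alpha_2=\alpha^{1/3}$ and $\ell=\log(e/\alpha)$. At each step we condition on the earlier signs.

For $u\in\mathcal N_\alpha$ we have $\|Vu\|_{(\alpha)}\le\alpha^{1/3}$. Apply \eqref{eq:had} to these vectors $Vu$, with $\gamma=\alpha_1$ and $p\lesssim\alpha N\ell$. This gives
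\[
\|V_1\|_{\alpha_1,\alpha}\lesssim\sqrt{\alpha_1\ell}+\alpha^{1/3}\sqrt\ell\lesssim\alpha^{1/3}\sqrt\ell.
\]
After transposition, this bound controls inputs of the larger sparsity $\alpha_1N$. Namely, $\|V_1^\T u\|_{(\alpha)}\lesssim\alpha^{1/3}\sqrt\ell$ for all $u\in\mathcal N_{\alpha_1}$. Apply \eqref{eq:had} to these vectors $V_1^\T u$, still splitting at scale $\alpha$, with $\gamma=\alpha_2$ and $p\lesssim\alpha_1N\ell$. We obtain
\[
\|V_2\|_{\alpha_2,\alpha_1}\lesssim\sqrt{\alpha_2\ell}+\alpha^{1/3}\sqrt\ell\,\sqrt{\alpha_1\ell/\alpha}\lesssim\alpha^{1/6}\ell.
\]
The scale has grown, but the norm bound has weakened. The third step squares that bound. Apply \eqref{eq:bil} to the pairs $(V_2u,V_2v)$ with $u,v\in\mathcal N_{\alpha_1}$, splitting at scale $\alpha_2$, with $p\lesssim\alpha_1N\ell$. Then
\[
\|V_3\|_{\alpha_1,\alpha_1}\lesssim\alpha^{1/6}\ell\,\Big(\alpha^{1/6}\ell+\sqrt{\alpha_1\ell/\alpha_2}\Big)\lesssim\alpha^{1/3}\ell^2 .
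\]
If $\alpha_*$ is small enough, this implies $\|V_3\|_{\alpha_1,\alpha_1}\le\alpha^{2/9}=\alpha_1^{1/3}$.
\end{proof}

\begin{lem}[Fast flattening]\label{lem:flat}
Let $1/N\le\alpha\le\alpha_*$, with $\alpha_*$ a sufficiently small absolute constant. There is a random product $V$ of
\[
O\Big(\Big(1+\frac{\log\log N}{\log(1/\alpha)}\Big)^2\Big)
\]
Hadamard and diagonal sign matrices that is $\alpha$-good with probability at least $1-N^{-3}$. Every $\alpha$-good matrix obeys \eqref{eq:flat}.
\end{lem}
\begin{proof}
Since $N\ge1/\alpha_*$, we may take $N$ large. Let $[A]_s$ be the largest norm of an $s\times s$ principal submatrix of $A$. We use a lemma of Rudelson and Vershynin \cite{RV}; see also \cite[Lemma 12.36]{FR}. If $v_1,\dots,v_N\in[-1,1]^N$, $s\le N$, and the $\varepsilon_i$ are independent signs, then
\[
\E\Big[\sum_i\varepsilon_iv_iv_i^\T\Big]_s\lesssim\sqrt s\,\log^2N\,\Big[\sum_iv_iv_i^\T\Big]_s^{1/2}.
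\]
For the rows of $\sqrt NH$, this reads $\E[HDH]_s\lesssim\sqrt{s/N}\log^2N$. The quantity $[HDH]_s$ is convex in the signs. It is $\sqrt{s/N}$-Lipschitz, because $\|Hu\circ Hv\|\le\sqrt{s/N}$ for $s$-sparse unit vectors $u,v$. For $1/N\le\gamma\le(\log N)^{-13}$, take $s=2\lceil\gamma N\rceil$. Concentration shows that, with probability at least $1-N^{-5}$,
\[
\|HDH\|_{\gamma,\gamma}\le[HDH]_s\le C\sqrt\gamma\log^2N\le\gamma^{1/3}.
\]

Let $J\ge0$ be the least integer with $\gamma:=\alpha^{(3/2)^J}\le(\log N)^{-13}$. Then $\gamma\ge\min\{\alpha,(\log N)^{-20}\}\ge1/N$. Start from $HDH$ and apply Lemma~\ref{lem:amplify} $J$ times. The result is $\alpha$-good except with probability $(3J+1)N^{-5}\le N^{-3}$. Each application doubles the number of factors and adds a constant. The final number of factors is thus $O(2^J)$, and
\[
2^J\le\big((3/2)^J\big)^2\lesssim\Big(1+\frac{\log\log N}{\log(1/\alpha)}\Big)^2 .
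\]

Finally, let $V$ be $\alpha$-good and let $x$ be a real unit vector. Apply \eqref{eq:bil} to the pairs $(V^\T u,x)$ with $u\in\mathcal N_\alpha$. Except with probability $e^{-\alpha N}$,
\[
\|VDx\|_{(\alpha)}\le C\alpha^{1/3}\sqrt{\log(e/\alpha)}\le\alpha^{1/4}.\qedhere
\]
\end{proof}

\begin{thebibliography}{99}\small
\bibitem{BR} S. Bahmani and J. Romberg. Efficient compressive phase retrieval with constrained sensing vectors. \emph{NIPS}, 2015. arXiv:1507.08254.
\bibitem{IVW1} M. Iwen, A. Viswanathan and Y. Wang. Robust sparse phase retrieval made easy. arXiv:1410.5295.
\bibitem{ZCL} H. Zhang, Y. Chi and Y. Liang. Median-truncated nonconvex approach for phase retrieval with outliers. \emph{IEEE Trans. Inform. Theory}, 2018.
\bibitem{DR} J. Duchi and F. Ruan. Solving (most) of a set of quadratic equalities: composite optimization for robust phase retrieval. arXiv:1705.02356.
\bibitem{IVW2} M. Iwen, A. Viswanathan and Y. Wang. Fast phase retrieval from local correlation measurements. arXiv:1501.02377.
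\bibitem{LN} Y. Li and V. Nakos. Sublinear-time algorithms for compressive phase retrieval. arXiv:1709.02917.
\bibitem{GWX} B. Gao, Y. Wang and Z. Xu. Stable signal recovery from phaseless measurements. arXiv:1504.01085.
\bibitem{XX} Y. Xia and Z. Xu. Instance optimality in phase retrieval. arXiv:2510.22578.
\bibitem{CM} J. Chen and A. Maleki. Instance optimal sparse recovery from nonlinear observations: a unified framework. arXiv:2609.02120.
\bibitem{HL} G. Huang and S. Li. PhaseLift for coded diffraction patterns: optimal sampling rate. arXiv:2608.02450.
\bibitem{Hu} Z. Hu, F. Mammadova, J. Tachella, M. Unser and J. Dong. Structured random models for phase retrieval with optical diffusers. arXiv:2510.14490.
\bibitem{AC} N. Ailon and B. Chazelle. The fast Johnson--Lindenstrauss transform and approximate nearest neighbors. \emph{SIAM J. Comput.}, 2009.
\bibitem{AL1} N. Ailon and E. Liberty. Fast dimension reduction using Rademacher series on dual BCH codes. \emph{Discrete Comput. Geom.}, 2009.
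\bibitem{AR} N. Ailon and H. Rauhut. Fast and RIP-optimal transforms. \emph{Discrete Comput. Geom.}, 2014.
\bibitem{Jain} V. Jain, N. Pillai, A. Sah, M. Sawhney and A. Smith. Fast and memory-optimal dimension reduction using Kac's walk. arXiv:2003.10069.
\bibitem{Chi} R. Chiclana. Randomly permuted orthogonal products and fast dimension reduction. arXiv:2608.18557.
\bibitem{RV} M. Rudelson and R. Vershynin. On sparse reconstruction from Fourier and Gaussian measurements. \emph{Comm. Pure Appl. Math.}, 2008.
\bibitem{AL2} N. Ailon and E. Liberty. An almost optimal unrestricted fast Johnson--Lindenstrauss transform. \emph{ACM Trans. Algorithms}, 2013.
\bibitem{KW} F. Krahmer and R. Ward. New and improved Johnson--Lindenstrauss embeddings via the restricted isometry property. arXiv:1009.0744.
\bibitem{NPW} J. Nelson, E. Price and M. Wootters. New constructions of RIP matrices with fast multiplication and fewer rows. \emph{SODA}, 2014.
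\bibitem{Ind} P. Indyk. Uncertainty principles, extractors, and explicit embeddings of $\ell_2$ into $\ell_1$. \emph{STOC}, 2007.
\bibitem{CFL} P. Chen, A. Fannjiang and G.-R. Liu. Phase retrieval by linear algebra. \emph{SIAM J. Matrix Anal. Appl.}, 2017.
\bibitem{WGE} G. Wang, G. Giannakis and Y. Eldar. Solving systems of random quadratic equations via truncated amplitude flow. \emph{IEEE Trans. Inform. Theory}, 2018.
\bibitem{Wal} I. Waldspurger. Phase retrieval with random Gaussian sensing vectors by alternating projections. \emph{IEEE Trans. Inform. Theory}, 2018.
\bibitem{BD} T. Blumensath and M. Davies. Iterative hard thresholding for compressed sensing. \emph{Appl. Comput. Harmon. Anal.}, 2009.
\bibitem{FR} S. Foucart and H. Rauhut. \emph{A Mathematical Introduction to Compressive Sensing}. Birkh\"auser, 2013.
\bibitem{Vil} C. Villani. \emph{Optimal Transport: Old and New}. Springer, 2009.
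\bibitem{Led} M. Ledoux. \emph{The Concentration of Measure Phenomenon}. AMS, 2001.
\end{thebibliography}

\end{document}
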